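# Carleson's theorem for noncommutative tori and von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square partial Fourier sums of every $L_2$ element of a noncommutative torus converge bilaterally almost uniformly. For $2<p<\infty$ we prove the noncommutative maximal inequality in $L_p$, and almost uniform convergence. These results hold for every trace-preserving torus action on a semifinite von Neumann algebra, and in particular for operator-valued Fourier series. We also prove a version for invariant states on algebras of any type, including type III. The main tool is an endpoint estimate for the operator-valued triangular Hilbert form.

## 1. Introduction

### Previous results

Carleson [C] proved that the Fourier series of an $L_2$ function converges almost everywhere. Hunt [Hu] extended this to $L_p$, $p>1$, and Fefferman [Fe] to polygonal partial sums. The corresponding question for noncommutative Fourier series has, to my knowledge, been open for every $p>1$, even for bounded elements of a noncommutative torus. The closest results are these.

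* Chen, Xu and Yin [CXY] proved maximal inequalities and pointwise convergence on noncommutative tori for Fejér, Poisson and Bochner–Riesz means. Fidaleo [Fi], whose paper is our starting point, introduced Fourier transforms for type III representations and studied norm convergence of Fejér and Abel means.
* For the partial sums themselves, convergence was known along suitably sparse subsequences (Hong, Wang and Wang [HWW]), and under logarithmic conditions on the coefficients (see Defant and Junge [DJ]).
* Hytönen and Lacey [HL] and Di Plinio [DP] bound the scalar function $\sup_N\|S_Nf(z)\|_X$ for Banach spaces $X$ that include noncommutative $L_p$-spaces. When transferred to a noncommutative torus, this gives only norm convergence.
* OpenAI [OA] recently bounded the scalar triangular Hilbert form at the exponents $(3,3,3)$. This form contains the scalar Carleson operator and the bilinear Hilbert transform [KTZ].

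### Main results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Compact groups carry their Haar probability measures. Fix a compact convex polytope $P\subset\mathbb R^d$ with $0$ in its interior, for example $[-1,1]^d$. Given a $\sigma$-weakly continuous action $\alpha$ of $\mathbb T^d$ on a von Neumann algebra $M$, put
$$x_m=\int_{\mathbb T^d}e^{-\mathrm i m\cdot z}\alpha_z(x)\,dz,\qquad S_Nx=\sum_{m\in NP\cap\mathbb Z^d}x_m\quad(N\ge1).$$

We say that $a\ge0$ *dominates* $y$ if $\pm\operatorname{Re}y\le a$ and $\pm\operatorname{Im}y\le a$. We write $\|\sup_N^+y_N\|_p$ for the infimum of $\|a\|_p$ over all $a$ dominating every $y_N$. This is equivalent to the usual $L_p(M;\ell_\infty)$ norm [JX]. For Lorentz spaces we use
$$\|x\|_{p,q}=\big\|(2^{k/p}\mu_{2^k}(x))_{k\in\mathbb Z}\big\|_{\ell_q},$$
where $\mu_t(x)$ denotes the generalized singular values. See [PX] for background.

**Theorem A.** *Suppose that $\alpha$ preserves a normal semifinite faithful trace $\tau$.*

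1. *For $x\in L_2(M)$ and $\lambda>0$ there is a projection $e\in M$ such that*
$$\tau(1-e)\le C\lambda^{-2}\|x\|_2^2,\qquad \sup_N\|e(S_Nx)e\|_\infty\le\lambda,\qquad \|e(S_Nx-x)e\|_\infty\to0 .$$
*In particular, $S_Nx\to x$ bilaterally almost uniformly.*

2. *For $2<p<\infty$ we have $\|\sup_N^+S_Nx\|_p\le C\|x\|_p$.*

3. *Let $2<p<\infty$. For $x\in L_{p,1}(M)$ there is $a\ge 0$ with $|S_Nx|^2\le a$ for all $N$ and $\|a\|_{p/2}\le C\|x\|_{p,1}^2$. For every $x\in L_p(M)$, $S_Nx\to x$ almost uniformly: there are projections $e$ with $\tau(1-e)$ arbitrarily small and $\|(S_Nx-x)e\|_\infty\to0$.*

*The constants depend only on $p$ and $P$.*

For the canonical action on the noncommutative torus $\mathbb T^d_\theta$, we have $S_Nx=\sum_{m\in NP}\hat x(m)U^m$. For translations on $L_\infty(\mathbb T^d)\bar\otimes M$, we obtain operator-valued Fourier series.

In the next theorem $M$ may be of type III, and $L_p(M)$ is Haagerup's space.

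**Theorem B.** *Suppose that $\alpha$ preserves a faithful normal state with density $D\in L_1(M)$. Then*
$$\big\|{\sup_N}^+S_Nx\big\|_p\le C\|x\|_p\quad(2<p<\infty),\qquad \big\|{\sup_N}^+D^{1/4}(S_Nx)D^{1/4}\big\|_1\le C\|x\|_2 .$$
*For $x\in L_p(M)$, $2<p<\infty$, there are $a\in L_p(M)_+$ and numbers $\varepsilon_N\to0$ such that $\varepsilon_Na$ dominates $S_Nx-x$. For $x\in L_2(M)$ the same holds for $D^{1/4}(S_Nx-x)D^{1/4}$, with $a\in L_1(M)_+$.*

This order convergence implies bilateral almost sure convergence [JX, §7]. Theorem B applies to all the representations in [Fi], because the states used there are invariant under $U\mapsto U$, $V\mapsto e^{\mathrm is}V$. In the notation of [Fi], the partial sums on $L_2(M)=\mathcal H_\omega$ are $\sum_{|k|\le N}\sum_{l\in\mathbb Z}\hat\xi(k,l)e^{kl}$.

Both theorems follow from a trilinear inequality. Let $g_t(s)=\sum_ne^{-tn^2}e^{\mathrm ins}$ be the heat kernel on $\mathbb T$. For $0<\delta<1$ put
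$$\kappa_\delta=\frac{3^{3/2}}{\mathrm i\,\Gamma(3/2)}\int_\delta^{1/\delta}t^{1/2}g_{3t}'''\,dt .$$
Direct integration gives
$$\lim_{\delta\to0}\int_{\mathbb T}\kappa_\delta(s)e^{\mathrm ins}\,ds=\operatorname{sgn}n .\tag{1}$$
Thus $\kappa_\delta$ is a smooth approximation of $-\mathrm i\,\mathrm{p.v.}\cot(s/2)$.

Let $(M,\tau)$ be semifinite. A *kernel* is a square-integrable element of $L_\infty(\mathbb T^2)\bar\otimes M$. For kernels $F_0,F_1,F_2$ define the cyclically symmetric form
$$\Lambda_\delta(F_0,F_1,F_2)=\int_{\mathbb T^3}\tau\big(F_0(s_0,s_1)F_1(s_1,s_2)F_2(s_2,s_0)\big)\,\kappa_\delta(s_0+s_1+s_2)\,ds .$$

**Theorem C.** *The following estimates hold with constants independent of $M$ and $\delta$.*

(a) *Suppose that $\|F_j\|_\infty\le1$ and $\|F_j\|_2^2\le r_j$ for $j=1,2$. Put $r=\min(r_1,r_2)$ and $R=\max(r_1,r_2)$. For $0<\varepsilon<1/2$,*
$$|\Lambda_\delta(F_0,F_1,F_2)|\le C_\varepsilon\|F_0\|_2\,r^{1/2}(R/r)^\varepsilon .$$

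(b) *If $2<p_1,p_2<\infty$, $1/p_1+1/p_2=1/2$ and $1\le q\le\infty$, then*
$$|\Lambda_\delta(F_0,F_1,F_2)|\le C\|F_0\|_2\|F_1\|_{p_1,q}\|F_2\|_{p_2,q'} .$$

(c) *If $2<p_0,p_1,p_2<\infty$ and $\sum_j1/p_j=1$, then*
$$|\Lambda_\delta(F_0,F_1,F_2)|\le C\prod_j\|F_j\|_{p_j}.$$

Already for $M=\mathbb C$, part (c) extends the trilinear bound of [OA], in periodic form, from one point to the whole open local $L_2$ range.

**Corollary D.** *With $p_j$ as in (c), let $f_j$ be trigonometric polynomials with values in $L_{p_j}(M)$. Uniformly in the integers $b_0,b_1,b_2$,*
$$\Big|\mathrm{p.v.}\iint\tau\big(f_0(y+b_0s)f_1(y+b_1s)f_2(y+b_2s)\big)\cot(s/2)\,ds\,dy\Big|\le C\prod_j\|f_j\|_{p_j}.$$

The Banach-valued bilinear Hilbert transform theorems of [AU, DLMV] require $\rho_j$-intermediate spaces with $\sum_j1/\rho_j>1$. This condition excludes Hölder triples of Schatten classes, which Corollary D covers.

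### Method and scope

From [OA] we take the Gaussian-weighted cyclic trace, the energy of two Gram operators at a vertex, the integration over a plane of centres, and the use of two Gaussian widths. We also borrow the idea of organizing the trace by its largest singular value. The trace representation goes back to [KTZ], and Gaussian telescoping to [Du].

The energy in [OA] is homogeneous of degree three in the inputs. To reach $L_2$ we use logarithmic energies, together with a family of energies that treats the two inputs differently (Lemma 3). We apply them separately at each level of singular values. The noncommutative maximal function is then encoded by taking one kernel to be a row and another a column.

I do not settle the range $1<p<2$. At $p=2$, I prove neither the strong $(2,2)$ inequality nor one-sided almost uniform convergence.

## 2. Energy estimates

Let $\mathcal B=B(L_2(\mathbb T))\bar\otimes M$, with the tensor trace $\operatorname{Tr}$. We regard kernels as integral operators in $L_2(\mathcal B)$, and functions on $\mathbb T$ as multiplication operators. Products in Sections 2 and 3 are compositions in $\mathcal B$. For a kernel $F$, the symbol $\|F\|_p$ still denotes its norm as a function on $\mathbb T^2$. The two $L_2$ norms agree.

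If $v,w$ are continuous probability densities, the Cauchy–Schwarz inequality gives
$$\|v^{1/2}Fw^{1/2}\|_{\mathcal B}\le\|F\|_\infty.\tag{2}$$
Put $\chi(x)=x/(1+x)$, which is operator monotone on $[0,\infty)$. We will use that, for self-adjoint $W$, the quantity $\operatorname{Tr}(XWYW)$ is nonnegative and increasing in $X,Y\ge0$.

Fix kernels $F,G$. For strictly positive continuous weights $\omega_0,\omega_1,\omega_2$, set
$$X=\omega_0^{1/2}F\omega_1^{1/2},\quad Y=\omega_1^{1/2}G\omega_2^{1/2},\quad A=X^*X,\quad B=YY^*,\quad a=\chi(A).$$
We use the energies
$$\mathcal E^0=-\operatorname{Tr}\log(1+A),\qquad \mathcal E^1=-\operatorname{Tr}\log(1+A+B),\qquad \mathcal E^2=\operatorname{Tr}\big[(a+\gamma B)^{2k+1}\big],$$
where $k\ge1$ is an integer and $0<\gamma\le1$. The operators $A,B$ depend smoothly on the weights, with values in $L_1(\mathcal B)\cap\mathcal B$. Hence the energies are smooth functions of the weights.

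For $t>0$ and $c\in\mathbb T^3$, we evaluate everything at
$$\omega_0=g_{2t}(\cdot-c_0),\qquad \omega_1=g_t(\cdot-c_1),\qquad \omega_2=g_{2t}(\cdot-c_2).$$
Put $\dot\omega_j=\partial_{c_j}\omega_j$ and $W=\dot\omega_1/\omega_1$. Let $\Pi=\{c\in\mathbb T^3:c_0+c_1+c_2=0\}$, and write
$$\langle h\rangle=\int_0^\infty\!\!\int_\Pi h(t,c)\,dc\,dt .$$
Any two coordinates on $\Pi$ are independent and uniformly distributed. Therefore
$$\int_\Pi\operatorname{Tr}A=\|F\|_2^2,\qquad \int_\Pi\operatorname{Tr}B=\|G\|_2^2.\tag{3}$$

For an energy $\mathcal E$, let $\mathcal E_{ij}$ be the derivative $\partial_{\epsilon_i}\partial_{\epsilon_j}$, at $\epsilon=0$, of
$$\mathcal E(\omega_0+\epsilon_0\dot\omega_0,\ \omega_1+\epsilon_1\dot\omega_1,\ \omega_2+\epsilon_2\dot\omega_2).$$
Define
$$\mathcal D\mathcal E=\mathcal E_{11}+2\mathcal E_{00}+2\mathcal E_{22}-5\mathcal E_{02}.$$

**Lemma 1.** *We have $-\frac d{dt}\int_\Pi\mathcal E=\int_\Pi\mathcal D\mathcal E$. Consequently, if $0\le h\le\mathcal D\mathcal E$, then $\langle h\rangle\le2\sup_t|\int_\Pi\mathcal E|$.*

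*Proof.* The heat equation and the chain rule give
$$\partial_t\mathcal E=2(\partial_{c_0}^2\mathcal E-\mathcal E_{00})+(\partial_{c_1}^2\mathcal E-\mathcal E_{11})+2(\partial_{c_2}^2\mathcal E-\mathcal E_{22}),$$
and $\partial_{c_0}\partial_{c_2}\mathcal E=\mathcal E_{02}$. Each constant vector field $\partial_{c_i}-\partial_{c_j}$ is tangent to $\Pi$. Thus $\int_\Pi\partial_{c_i}f=\int_\Pi\partial_{c_j}f$ for every smooth $f$ on $\mathbb T^3$. Applying this twice yields $\int_\Pi\partial_{c_j}^2\mathcal E=\int_\Pi\mathcal E_{02}$ for each $j$. This proves the identity, and integration in $t$ proves the consequence. ∎

Every positive semidefinite real symmetric form $\beta$ satisfies
$$2\beta(U,U)+2\beta(V,V)-5\beta(U,V)\ge-\tfrac98\beta(U,U),\tag{4}$$
because the difference of the two sides is $2\beta(V-\frac54U,V-\frac54U)$.

**Lemma 2.** $\big\langle\operatorname{Tr}(\chi(A)W\chi(B)W)\big\rangle\lesssim\|F\|_2^2+\|G\|_2^2$.

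*Proof.* The Hessian of $T\mapsto-\operatorname{Tr}\log(1+T)$ is
$$\beta_T(U,V)=\operatorname{Tr}\big((1+T)^{-1}U(1+T)^{-1}V\big).$$
For self-adjoint $U$, the number $\beta_T(U,U)$ is nonnegative and decreasing in $T\ge0$.

The operator $A$ is linear in $\omega_0$ and independent of $\omega_2$. The reverse holds for $B$. Put
$$A'=\partial_{c_0}A,\qquad B'=\partial_{c_2}B,\qquad I=\operatorname{Tr}(aWaW),\qquad J=\beta_A(A',A').$$

Changing $\omega_1$ to $\omega_1+\epsilon\dot\omega_1$ changes $T\in\{A,A+B\}$ to $(1+\epsilon W)^{1/2}T(1+\epsilon W)^{1/2}$. This operator has the same singular values as $T+\epsilon T^{1/2}WT^{1/2}$. The corresponding second derivative of the energy is therefore $\operatorname{Tr}(\chi(T)W\chi(T)W)$. In particular,
$$\mathcal D\mathcal E^0=I+2J.\tag{5}$$

Now take $T=A+B$. Operator monotonicity gives $\mathcal E^1_{11}\ge\operatorname{Tr}(\chi(A)W\chi(B)W)$. By (4), the other three terms of $\mathcal D\mathcal E^1$ sum to at least $-\frac98\beta_T(A',A')\ge-\frac98J$. Hence
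$$\mathcal D(\mathcal E^0+\mathcal E^1)\ge\operatorname{Tr}(\chi(A)W\chi(B)W).$$
Apply Lemma 1, using (3) and $\log(1+x)\le x$. ∎

The next lemma makes a uniformly small $G$ much less costly than its $L_2$ norm.

**Lemma 3.** *If $\|G\|_\infty\le1$ and $k\ge1$, then*
$$\big\langle\operatorname{Tr}(\chi(A)^{2k}WBW)\big\rangle\le C_k\big(\|F\|_2^2+\|G\|_\infty^{4k}\|G\|_2^2\big).$$

*Proof.* Put $\nu=2k+1$, $T=a+\gamma B$ and $H=\|T^kWT^{1/2}\|_2^2$. By (2), $a\le T\le2$. We claim that
$$\mathcal D\mathcal E^2\ge H-C_k(I+J).\tag{6}$$

*The outer weights.* The Hessian of $\operatorname{Tr}T^\nu$ is
$$\beta(U,V)=\nu\sum_{i+j=\nu-2}\operatorname{Tr}(T^iUT^jV),$$
and $0\le\beta(U,U)\le C_k\|U\|_2^2$ for self-adjoint $U$. Let $\rho=(1+A)^{-1}$. Along the line $A+\epsilon A'$, the first two derivatives of $a=1-\rho$ are
$$a'=\rho A'\rho,\qquad a''=-2\rho A'\rho A'\rho .$$
Since $\rho\le1$, we have $\|a'\|_2^2\le J$ and $\|a''\|_1\le2J$. Moreover,
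$$\mathcal E^2_{00}=\beta(a',a')+\nu\operatorname{Tr}(T^{\nu-1}a''),\quad \mathcal E^2_{22}=\beta(\gamma B',\gamma B'),\quad \mathcal E^2_{02}=\beta(a',\gamma B').$$
By (4), $2\mathcal E^2_{00}+2\mathcal E^2_{22}-5\mathcal E^2_{02}\ge-C_kJ$.

*The middle weight.* For small $\epsilon$ and $Z=(1+\epsilon W)^{1/2}$,
$$\chi(ZAZ)=ZA(1+Z^2A)^{-1}Z=Za(1+\epsilon Wa)^{-1}Z .$$
By cyclicity of the trace, the perturbed energy is $\operatorname{Tr}T_\epsilon^\nu$, where
$$\begin{aligned}T_\epsilon&=\big(a(1+\epsilon Wa)^{-1}+\gamma B\big)(1+\epsilon W)\\&=T+\epsilon(TW-aWa)+\epsilon^2(aWaWa-aWaW)+O(\epsilon^3).\end{aligned}$$
Differentiating twice gives
$$\begin{aligned}\frac{\mathcal E^2_{11}}{\nu}={}&\sum_{i+j=\nu-2}\operatorname{Tr}(T^{i+1}WT^{j+1}W)+\sum_{i+j=\nu-2}\operatorname{Tr}(T^i\,aWa\,T^j\,aWa)\\&+2\operatorname{Tr}(T^{\nu-1}aWaWa)-2\sum_{i+j=\nu-1}\operatorname{Tr}(aWa\,T^iWT^j).\end{aligned}$$
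All terms before the last sum are nonnegative, and the first sum is at least $2H$. In the last sum, $\max(i,j)\ge k$. Using $a\le T\le2$, we obtain
$$|\operatorname{Tr}(aWa\,T^iWT^j)|\le\|a^{1/2}Wa^{1/2}\|_2\,\|T^{i+1/2}WT^{j+1/2}\|_2\le C_k\sqrt{IH}.$$
Thus $\mathcal E^2_{11}\ge H-C_kI$, which proves (6).

By (5) and (6), $H\le\mathcal D(\mathcal E^2+C_k\mathcal E^0)$. Also
$$0\le\mathcal E^2\le2^\nu(\operatorname{Tr}a^\nu+\operatorname{Tr}B^\nu)\le2^\nu\big(\operatorname{Tr}A+\|G\|_\infty^{4k}\operatorname{Tr}B\big).$$
Since $\gamma B\le T$, Lemma 1 and (3) give
$$\gamma\,\big\langle\|(a+\gamma B)^kWB^{1/2}\|_2^2\big\rangle\le C_k\big(\|F\|_2^2+\|G\|_\infty^{4k}\|G\|_2^2\big).\tag{7}$$

Finally, $(a+\gamma B)^k$ is an operator-valued polynomial of degree at most $k$ in $\gamma$. By Lagrange interpolation, $a^k$ is a linear combination of its values at $\gamma=i/(k+1)$, $1\le i\le k+1$, with coefficients depending only on $k$. The lemma follows from (7) and the triangle inequality. ∎

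**Lemma 4.** *Suppose that $\|F\|_2^2\le u\le r$, $\|G\|_2^2\le r$ and $\|G\|_\infty\le1$. For every $\varepsilon>0$,*
$$\big\langle\operatorname{Tr}(\chi(A)W\chi(B)W)\big\rangle\le C_\varepsilon\,u\,(r/u)^\varepsilon .$$

*Proof.* Choose $k\ge1$ with $\nu=2k+1\ge1/\varepsilon$. Let $h$ run over the powers of two in $[u/r,1]$, and let $h_0<2u/r$ be the smallest. For $x\ge0$,
$$\chi(x)\le2h_0\,\chi(x/h_0)+2\cdot4^k\sum_hh\,\chi(x/h)^{2k}.$$
Indeed, the first term suffices when $x\le h_0$. Otherwise use the largest $h\le x$.

Insert this inequality for $\chi(A)$. By Lemma 2 applied to $h_0^{-1/2}F$ and $G$, the first term contributes at most $Ch_0(u/h_0+r)\lesssim u$.

For the other terms use $\chi(B)\le B$. Apply Lemma 3 to $h^{-1/2}F$ and $bG$, where $b^{2\nu}=u/(hr)\le1$. This gives
$$h\,\big\langle\operatorname{Tr}(\chi(A/h)^{2k}WBW)\big\rangle\le C_k\,hb^{-2}\big(u/h+b^{2\nu}r\big)=2C_k\,u\,(hr/u)^{1/\nu}.$$
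The sum over $h$ is geometric and has the required bound. ∎

## 3. Proof of Theorem C

### A trace formula

Indices are taken modulo $3$. For $t>0$ and $c\in\Pi$, put
$$w_j=g_{2t}(\cdot-c_j),\qquad V_j=g_t'(\cdot-c_j)/w_j,\qquad K_j=w_j^{1/2}F_jw_{j+1}^{1/2}.$$
Termwise comparison in the formula $g_t(s)=\sqrt{\pi/t}\sum_ne^{-(s+2\pi n)^2/4t}$ gives
$$g_t\le\sqrt2\,g_{2t},\qquad \|V_j\|_\infty\le t^{-1/2}.\tag{8}$$
Since $g_t'*g_t'*g_t'=g_{3t}'''$, Fubini's theorem gives
$$\Lambda_\delta(F_0,F_1,F_2)=\frac{3^{3/2}}{\mathrm i\,\Gamma(3/2)}\int_\delta^{1/\delta}\!\!\int_\Pi t^{1/2}\operatorname{Tr}(V_0K_0V_1K_1V_2K_2)\,dc\,dt.\tag{9}$$

For kernels $F,G$, let $K=w_0^{1/2}Fw_1^{1/2}$ and $L=w_1^{1/2}Gw_2^{1/2}$. Define
$$Q(F,G)=\Big\langle\big\|(1+KK^*)^{-1/2}KV_1L(1+L^*L)^{-1/2}\big\|_2^2\Big\rangle .$$
In the notation of Section 2, $KV_1L=-XWY$. By (8), $XX^*\le\sqrt2KK^*$ and $Y^*Y\le\sqrt2L^*L$. Since inversion reverses order, the integrand is at most
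$$2\big\|(1+XX^*)^{-1/2}XWY(1+Y^*Y)^{-1/2}\big\|_2^2=2\operatorname{Tr}(\chi(A)W\chi(B)W).$$
Thus $Q(F,G)$ satisfies the bounds of Lemmas 2 and 4. Taking adjoints and exchanging $c_0,c_2$ shows that $Q(G,F)$ satisfies the same bounds.

### Part (a)

Normalize $\|F_0\|_2=1$. For $n\in\mathbb Z$ define
$$\lambda_0(n)=2^{-n/2},\qquad \lambda_j(n)=\min(1,2^{-n}r_j)^{1/2}\quad(j=1,2).$$
Truncate the singular values of $K_j$ at these levels:
$$K_j^{(n)}=K_j\,1_{[0,\lambda_j(n)]}(|K_j|),\qquad \Theta_n=\operatorname{Tr}\big(V_0K_0^{(n)}V_1K_1^{(n)}V_2K_2^{(n)}\big).$$
By (2), $\Theta_n$ equals the trace in (9) when $n$ is sufficiently negative. Also $|\Theta_n|\le t^{-3/2}\lambda_0(n)\|K_1\|_2\|K_2\|_2\to0$ as $n\to\infty$. It therefore suffices to bound $\sum_n t^{1/2}|\Theta_n-\Theta_{n+1}|$ after integration in $(t,c)$.

Fix $n$, and write $u=2^n$, $\lambda_j=\lambda_j(n)$ and $\Delta_j=K_j^{(n)}-K_j^{(n+1)}$. Call $j$ *active* if $\lambda_j(n+1)<\lambda_j(n)$. If $j$ is not active, then $\Delta_j=0$.

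Changing one factor at a time expresses $\Theta_n-\Theta_{n+1}$ as a sum, over the active $j$, of terms
$$\operatorname{Tr}\big(V_{j-1}K'_{j-1}V_j\Delta_jV_{j+1}K'_{j+1}\big),\qquad K_i'\in\{K_i^{(n)},K_i^{(n+1)}\}.$$
The nonzero spectrum of $|\Delta_j|$ is bounded below by $\lambda_j/\sqrt2$. Hence $\Delta_j=\Delta_j\Delta_j^+\Delta_j$, where the generalized inverse $\Delta_j^+$ has norm at most $\sqrt2/\lambda_j$. By Hölder's inequality and (8), the term has modulus at most
$$\frac{\sqrt2}{\lambda_j\sqrt t}\,\big\|K'_{j-1}V_j\Delta_j\big\|_2\big\|\Delta_jV_{j+1}K'_{j+1}\big\|_2 .$$
A singular-value truncation can be effected by a projection on either side. Both norms therefore only increase if $K_i'$ and $\Delta_j$ are replaced by $K_i^{(n)}$ and $K_j^{(n)}$.

Functional calculus gives
$$\big\|K_i^{(n)}V_{i+1}K_{i+1}^{(n)}\big\|_2\le2\lambda_i\lambda_{i+1}\,q_i^{1/2},$$
where $q_i$ is the integrand of $Q(F_i/\lambda_i,F_{i+1}/\lambda_{i+1})$, with the centres permuted cyclically. It follows that
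$$t^{1/2}|\Theta_n-\Theta_{n+1}|\lesssim\lambda_0\lambda_1\lambda_2\sum_{j\ \mathrm{active}}(q_{j-1}+q_j).\tag{10}$$

If $j$ is active, then $\|F_j/\lambda_j\|_2^2\le2u$. For $j=1,2$ this holds because being active means $r_j<2u$. For any other index $i$ there are two possibilities: either $\|F_i/\lambda_i\|_2^2\le2u$, or $F_i/\lambda_i=F_i$ is a contraction with $2u<r_i\le R$. Lemma 2 applies in the first case and Lemma 4 in the second. Hence
$$\langle q_{j-1}+q_j\rangle\le C_\varepsilon\,u\max(1,R/u)^\varepsilon$$
for every active $j$.

Integrate (10) and sum over the dyadic numbers $u$. By (9),
$$|\Lambda_\delta|\lesssim_\varepsilon\sum_{u\le r}u^{1/2}\Big(\frac Ru\Big)^\varepsilon+\sum_{r<u\le R}r^{1/2}\Big(\frac Ru\Big)^\varepsilon+\sum_{u>R}\Big(\frac{rR}u\Big)^{1/2}\lesssim_\varepsilon r^{1/2}\Big(\frac Rr\Big)^\varepsilon .$$
This proves (a).

### Parts (b) and (c)

Work now in the algebra $L_\infty(\mathbb T^2)\bar\otimes M$. Let $e_k$ be the spectral projection of $|F|$ for the interval $(\mu_{2^{k+1}}(F),\mu_{2^k}(F)]$. These projections are orthogonal, and $e_k$ has trace at most $2^{k+1}$. Thus
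$$F=\sum_k\mu_{2^k}(F)\,F^{[k]},\qquad F^{[k]}=F^{[k]}e_k,\quad \|F^{[k]}\|_\infty\le1,\quad \|F^{[k]}\|_2^2\le2^{k+1}.\tag{11}$$
For a kernel the series converges in $L_3$. For fixed $\delta$ the form $\Lambda_\delta$ is continuous on $L_3\times L_3\times L_3$, so we may expand it.

For (b), choose $\varepsilon<\min(1/p_1,1/p_2)$. Part (a) gives, for some $\eta>0$,
$$|\Lambda_\delta(F_0,F_1^{[k]},F_2^{[l]})|\lesssim\|F_0\|_2\,2^{k/p_1+l/p_2}\,2^{-\eta|k-l|}.$$
Sum with $k-l$ fixed using Hölder's inequality, and then sum over $k-l$.

For (c), consider $F_0^{[k_0]},F_1^{[k_1]},F_2^{[k_2]}$. Order the indices so that $k_i\le k_j\le k_l$. By cyclic symmetry we may apply (a) with the $i$-th kernel in the $L_2$ position. The resulting bound is a constant times
$$2^{(k_i+k_j)/2+\varepsilon(k_l-k_j)}=2^{\sum_hk_h/p_h}\;2^{-(1/2-1/p_i)(k_j-k_i)}\;2^{-(1/p_l-\varepsilon)(k_l-k_j)}.$$
For $\varepsilon<\min_h1/p_h$, the last two factors decay exponentially in the differences of the indices. Sum with these differences fixed, using Hölder's inequality and $\|F\|_{p,p}\lesssim\|F\|_p$. Then sum over the differences. This completes the proof of Theorem C. ∎

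**Proof of Corollary D.** By density, assume that the coefficients of the $f_j$ lie in $L_2(M)\cap M$. With $s=s_0+s_1+s_2$ and $y$ fixed, put
$$F_j=f_j(y+b_js-b_1s_0-b_2s_1-b_0s_2).$$
This function does not depend on $s_{j+2}$. Apply Theorem C(c), integrate in $y$ using Hölder's inequality, and let $\delta\to0$ using (1). ∎

## 4. Proof of Theorem A

We begin with a variant of the standard duality for noncommutative maximal norms (compare [JX, §2]).

**Lemma 5.** *Let $1\le p<\infty$, with $\tau$ finite if $p=1$. Let $y_1,\dots,y_n\in L_p(M)$ be self-adjoint, and let $\lambda\ge0$ and $K>0$. Suppose that*
$$\sum_i\tau(y_iz_i)\le\lambda\tau(z)+K\|z\|_{p'},\qquad z=\sum_iz_i,$$
*for all positive $z_i\in L_1(M)\cap M$. Then there is $a\ge0$ with $\|a\|_p\le2K$ and $y_i\le\lambda+a$ for every $i$.*

*Proof.* Let $\mathcal C$ be the convex set of self-adjoint tuples $(y_i')$ in $L_p(M)^n$ for which some $a\ge0$ satisfies $\|a\|_p\le K$ and $y_i'\le\lambda+a$ for all $i$.

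Suppose that $(y_i)\notin\overline{\mathcal C}$, and separate it strictly from $\mathcal C$ by a self-adjoint tuple $(z_i)$ in $L_{p'}(M)^n$. Since $\mathcal C$ is stable under subtracting positive tuples, each $z_i$ is positive. Test on the constant tuples $\lambda e+a$, where $e$ is a projection of finite trace. This gives
$$\sum_i\tau(y_iz_i)>\lambda\tau(z)+K\|z\|_{p'}.$$
If $p=1$, this contradicts the hypothesis. If $p>1$, it does so after replacing $z_i$ by $z_i1_{[1/k,k]}(z_i)$ for large $k$.

We may therefore choose $(y_i')\in\mathcal C$ with $\sum_i\|y_i-y_i'\|_p\le K$. Add $\sum_i|y_i-y_i'|$ to the corresponding $a$. ∎

Call $x\in L_1(M)\cap M$ a *polynomial* if only finitely many $x_m$ are nonzero.

### Step 1: circle actions

Let $d=1$ and let $x$ be a polynomial. Put
$$H_nx=\sum_l\operatorname{sgn}(l-n)\,x_l\qquad(n\in\mathbb Z).$$
This family has finitely many distinct members.

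Take finitely many integers $n_i$ and elements $u_i,v_i\in L_2(M)\cap M$. Using matrix units $e_{ij}$, define kernels over a matrix amplification of $M$, with the unnormalized matrix trace:
$$\begin{aligned}F_0(s_0,s_1)&=e_{11}\otimes\alpha_{s_0+s_1}(x),\\ F_1(s_1,s_2)&=\sum_ie^{-\mathrm in_i(s_1+s_2)}\,e_{1i}\otimes\alpha_{-s_2}(u_i),\\ F_2(s_2,s_0)&=\sum_ie^{-\mathrm in_is_0}\,e_{i1}\otimes\alpha_{-s_2}(v_i).\end{aligned}$$
With $s=s_0+s_1+s_2$, the trace of their pointwise product is $\sum_{i,l}e^{\mathrm i(l-n_i)s}\tau(x_lu_iv_i)$. By (1),
$$\sum_i\tau\big((H_{n_i}x)u_iv_i\big)=\lim_{\delta\to0}\Lambda_\delta(F_0,F_1,F_2).\tag{12}$$
The three kernels have the same singular values as
$$x,\qquad \Big(\sum_iu_iu_i^*\Big)^{1/2},\qquad \Big(\sum_iv_i^*v_i\Big)^{1/2},$$
respectively. We draw three consequences. In each, $z_i\in L_1(M)\cap M$ are positive and $z=\sum_iz_i$.

*Strong type.* Let $y_i=\operatorname{Re}(\zeta_iH_{n_i}x)$ enumerate the distinct elements of this form with $\zeta_i^4=1$. Take $u_i=\zeta_iz_i^{1/2}$ and $v_i=z_i^{1/2}$ in (12). Theorem C(c), with exponents $(p,2p',2p')$, gives
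$$\sum_i\tau(y_iz_i)\lesssim\|x\|_p\|z\|_{p'}\qquad(2<p<\infty).$$
By Lemma 5, $\|\sup_n^+H_nx\|_p\lesssim\|x\|_p$.

*Weak type.* Normalize $\|x\|_2=1$ and make the same choice. Theorem C(b), with $p_1=p_2=4$ and $q=2$, gives for every $R>0$
$$\sum_i\tau(y_iz_i)\lesssim\sum_k2^{k/2}\mu_{2^k}(z)\lesssim R^{-1/2}\|z\|_1+R^{1/6}\|z\|_3 .$$
Here we used $\mu_t(z)\le t^{-1}\|z\|_1$ for $t>R$, and $\mu_t(z)\le t^{-1/3}\|z\|_3$ for $t\le R$.

Let $R$ be a sufficiently large constant times $\lambda^{-2}$. Lemma 5 provides $a\ge0$ with $y_i\le\lambda/4+a$ and $\|a\|_{3/2}\lesssim\lambda^{-1/3}$. The projection $e=1_{[0,\lambda/4]}(a)$ then satisfies
$$\sup_n\|e(H_nx)e\|_\infty\le\lambda,\qquad \tau(1-e)\le\big(4\|a\|_{3/2}/\lambda\big)^{3/2}\lesssim\lambda^{-2}.$$

*One-sided estimate.* Put $\Sigma=\sum_i\tau(|H_{n_i}x|^2z_i)$. Take $u_i=z_i^{1/2}$ and $v_i=z_i^{1/2}(H_{n_i}x)^*$. Then (12) equals $\Sigma$, and $\|F_2\|_2^2=\Sigma$. Apply Theorem C(b) to $(F_2,F_0,F_1)$, with $p_1=p$ and $q=1$. Since $p_2/2=(p/2)'$, we obtain
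$$\Sigma\lesssim\Sigma^{1/2}\,\|x\|_{p,1}\,\|z\|_{(p/2)'}^{1/2}.$$
Lemma 5 gives $a$ with $|H_nx|^2\le a$ for all $n$ and $\|a\|_{p/2}\lesssim\|x\|_{p,1}^2$.

### Step 2: polytopes

We use Fefferman's reduction [Fe]. Let $d$ be arbitrary, let $x$ be a polynomial with finite spectrum $E$, and let $\ell$ be a real linear form.

By rational approximation, there is $v\in(2\mathbb Z)^d$ such that $\ell(m)<\ell(m')$ implies $v\cdot m<v\cdot m'$ for $m,m'\in E$. Each truncation of $x$ to a half-space $\{\ell\le b\}$ or $\{\ell<b\}$ then equals $\frac12(x-H_nx)$ for some odd $n$. Here $H_n$ refers to the circle action $s\mapsto\alpha_{sv}$. Also $x=H_nx$ for sufficiently negative $n$. The family of these truncations therefore satisfies all three estimates of Step 1.

In particular, half-space projections are bounded on $L_p$ for $2<p<\infty$. They are contractive on $L_2$. By real interpolation they are bounded on $L_{p,1}$ for $2<p<\infty$.

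Write $P=\{\ell_1\le1,\dots,\ell_L\le1\}$. Let $\Gamma_i$ consist of those $m$ for which $i$ is the first index maximizing $\ell_i(m)$. Each $\Gamma_i$ is an intersection of $L-1$ half-spaces, so the projection onto $\Gamma_i$ is bounded on all the spaces just listed. Since
$$S_Nx=\sum_{i=1}^L\ \sum_{m\in\Gamma_i,\ \ell_i(m)\le N}x_m,$$
the three maximal estimates of Theorem A hold for polynomials. One adds the $L$ majorants, or takes the infimum of the $L$ projections at level $\lambda/L$. For the one-sided estimate, use $|\sum_iy_i|^2\le L\sum_i|y_i|^2$.

### Step 3: general elements and convergence

Polynomials are dense in $L_p$ for $2\le p<\infty$, and in $L_{p,1}$ for $2<p<\infty$. Indeed, $L_1\cap M$ is dense, and the Fejér means of an element of $L_1\cap M$ converge in $L_1$ and stay bounded in $M$. In the relevant space, write
$$x=\sum_{k\ge1}x^{(k)},\qquad x^{(k)}\text{ a polynomial},\qquad \|x^{(k)}\|\lesssim8^{-k}\|x\|.\tag{13}$$

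For part 1, choose a projection $e_k$ for $x^{(k)}$ at level $2^{-k}\lambda$, and let $e=\bigwedge_ke_k$. Then $\tau(1-e)\lesssim\lambda^{-2}\|x\|_2^2$, and
$$\|e(S_Nx^{(k)})e\|_\infty\le2^{-k}\lambda\quad\text{for all }N,k.$$
Summing over $k$ gives the maximal bound. For each $k$ we have $S_Nx^{(k)}=x^{(k)}$ when $N$ is large. Dominated convergence in $k$ therefore gives $\|e(S_Nx-x)e\|_\infty\to0$.

For part 2, add the majorants of the families $(S_Nx^{(k)})_N$.

For part 3, choose $a_k\ge|S_Nx^{(k)}|^2$ with $\|a_k\|_{p/2}\lesssim\|x^{(k)}\|_{p,1}^2$. Put $a=\sum_k4^ka_k$. Then $\|a\|_{p/2}\lesssim\|x\|_{p,1}^2$, and convexity gives $|S_Nx|^2\le\sum_k2^ka_k\le a$.

For $e=1_{[0,\lambda^2]}(a)$ we have $\|(S_Nx^{(k)})e\|_\infty\le2^{-k}\lambda$. As before, $\|(S_Nx-x)e\|_\infty\to0$. Since $\tau(1-e)\to0$ as $\lambda\to\infty$, this is almost uniform convergence on $L_{p,1}$. It extends to $L_p$ because $L_p\subset L_{p_1,1}+L_{p_2,1}$ for $2<p_1<p<p_2<\infty$. ∎

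## 5. Proof of Theorem B

We first prove a tracial estimate with an invariant density.

**Lemma 6.** *Let $\tau$ be a finite $\alpha$-invariant trace. Let $h\in L_1(M)_+$ be $\alpha$-invariant, with $\tau(h)=1$. For every polynomial $x$,*
$$\big\|{\sup_N}^+h^{1/4}(S_Nx)h^{1/4}\big\|_1\lesssim\|x\|_2 .$$

*Proof.* By Step 2 above, it suffices to treat the family $H_nx$ for a circle action. As in (11), write $h^{1/4}=\sum_kc_kh_k$, where $c_k=\mu_{2^k}(h)^{1/4}$ and $0\le h_k\le e_k$. The projections $e_k$ are orthogonal and invariant, and $\tau(e_k)\le2^{k+1}$. The numbers $b_k=2^{k/4}c_k$ satisfy $\sum_kb_k^4\le2$.

Let $z_i\ge0$ with $\sum_iz_i\le1$, and let $|\zeta_i|=1$. Invariance of the $e_k$ gives
$$\sum_i\zeta_i\,\tau\big(h^{1/4}(H_{n_i}x)h^{1/4}z_i\big)=\sum_{k,l}c_kc_l\sum_i\tau\big(H_{n_i}(e_lxe_k)\,(\zeta_ih_kz_i^{1/2})(z_i^{1/2}h_l)\big).$$
Apply (12) and Theorem C(a), with $\varepsilon=1/8$, to each inner sum. The modulus of the whole expression is at most a constant times
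$$\sum_{k,l}b_kb_l\,2^{-|k-l|/8}\|e_lxe_k\|_2\le\|x\|_2\Big(\sum_{k,l}b_k^2b_l^2\,2^{-|k-l|/4}\Big)^{1/2}\lesssim\|x\|_2 .$$
The first inequality uses the orthogonality of the elements $e_lxe_k$ in $L_2$. Lemma 5 with $p=1$ finishes the proof. ∎

Now let $\varphi$ be the invariant state of Theorem B. We use Haagerup's reduction theorem [HJX, Theorems 2.1 and 3.1] in the following form.

> There is a von Neumann algebra $\mathcal R\supset M$ with a faithful normal conditional expectation $\mathbb E:\mathcal R\to M$. There are increasing finite subalgebras $\mathcal R_n\subset\mathcal R$, each the range of a $(\varphi\circ\mathbb E)$-preserving conditional expectation, such that $\bigcup_nL_p(\mathcal R_n)$ is dense in $L_p(\mathcal R)$ for $1\le p<\infty$.

The inclusions of $L_p(M)$ and $L_p(\mathcal R_n)$ in $L_p(\mathcal R)$ preserve norms, order and products, and identify the densities $D$. The map $\mathbb E$ induces a positive contractive projection onto $L_p(M)$. Each $L_p(\mathcal R_n)$ is identified, compatibly with these structures, with a tracial $L_p$-space.

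For $2<p<\infty$, put $\iota(y)=y$ and $q=p$. For $p=2$, put $\iota(y)=D^{1/4}yD^{1/4}$ and $q=1$. Consider the following assertion about an algebra $\mathcal Q\in\{\mathcal R_n,\mathcal R,M\}$.

> For every trigonometric polynomial $f:\mathbb T^d\to L_p(\mathcal Q)$ there is $a\in L_q(\mathbb T^d;L_q(\mathcal Q))$, with $\|a\|_q\le C\|f\|_p$, such that $a(z)$ dominates every $\iota(S_Nf(z))$ for almost every $z$.

For $\mathcal Q=\mathcal R_n$, this is Theorem A(2) or Lemma 6, applied to translations on $L_\infty(\mathbb T^d)\bar\otimes\mathcal R_n$. The constant does not depend on $n$.

For $\mathcal Q=\mathcal R$, approximate the finitely many coefficients of $f$ by elements of some $L_p(\mathcal R_n)$. If the coefficient errors are $\eta_m$, all errors in the partial sums are dominated by
$$\sum_m\big(|\operatorname{Re}\iota(\eta_m)|+|\operatorname{Im}\iota(\eta_m)|\big),$$
whose $L_q$ norm is arbitrarily small. The assertion for $M$ follows by applying $\mathbb E$.

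The action $\alpha$ extends to strongly continuous groups of positive isometries on the spaces $L_p(M)$, and it commutes with $\iota$. If $x\in L_p(M)$ has finite spectrum, apply the assertion to $f(z)=\alpha_z(x)$. The element $\int\alpha_{-z}(a(z))\,dz$ dominates every $\iota(S_Nx)$ and has $L_q$ norm at most $C\|x\|_p$.

For general $x$, Fejér approximation gives a decomposition (13) into elements of finite spectrum. Let $a_k$ be the majorant just constructed for $x^{(k)}$, and put $a=\sum_k2^ka_k$. Then $\|a\|_q\lesssim\|x\|_p$, and $a$ dominates every $\iota(S_Nx)$.

Once $S_Nx^{(k)}=x^{(k)}$ for all $k\le K$, the element $\iota(S_Nx-x)$ is dominated by $2\sum_{k>K}a_k\le2^{-K}a$. This proves the convergence statement. ∎
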